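# Linear programming with $O(\sqrt{\mathrm{rank}}\cdot\log m\cdot\log(mU/\epsilon))$ linear system solves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve $\min\{c^\top x: A^\top x=b,\ l\le x\le u\}$, where $A\in\mathbb R^{m\times n}$, to accuracy $\epsilon$ using $O(\sqrt n\,\log m\,\log(mU/\epsilon))$ linear systems in matrices $A^\top DA$ with $D$ positive diagonal. The best previous bound, due to Song, has $\log^4m$ in place of $\log m$. The bound of Lee and Sidford has $\log^{13}m$. Our method computes no Lewis weights and uses four solves per iteration.

## 1. Introduction

We study the linear program
$$\mathrm{OPT}=\min_{x\in\Omega}c^\top x,\qquad \Omega=\{x\in\mathbb R^m: A^\top x=b,\ l\le x\le u\},$$
in the setting of [LS19, S26]. The matrix $A\in\mathbb R^{m\times n}$ has full column rank. For each $i$ we have $l_i<u_i$, and at least one of these endpoints is finite.

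We are given $\epsilon\in(0,1)$ and a point $x^0\in\Omega$ with $l<x^0<u$. We are also given a number $U$ such that $U/4$ bounds each of the following from above:

- $1$, $\|c\|_\infty$, and the $\ell_\infty$ diameter of $\Omega$;
- the distance from any $x_i^0$ to a finite endpoint of $[l_i,u_i]$, and the reciprocal of that distance.

Put $L=\log(mU/\epsilon)$. A *solve* computes $(A^\top DA)^{-1}y$ for one positive diagonal $D$ and one vector $y$. Its work and depth are at most $\mathcal T_w\ge \operatorname{nnz}(A)+m$ and $\mathcal T_d\ge1$. As in [S26], arithmetic is exact. Elementary functions have unit cost.

### Previous results

Classical path following takes $O(\sqrt m\,L)$ solves [R88]. Lee and Sidford [LS14, LS19] replaced $m$ by $n$ up to logarithmic factors. Song [S26] reduced those factors and conjectured that $O(\sqrt n\,L)$ solves suffice.

| Source | Number of solves |
|---|---|
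| Lee and Sidford [LS19] | $O(\sqrt n\,\log^{13}m\cdot L)$ |
| Song [S26] | $O(\sqrt n\,\log^{4}m\cdot L)$ |
| This paper | $O(\sqrt n\,\log m\cdot L)$ |

In its refined form, Song's factor is $\log(4m/n)\log^3(4m)$. His depth bound is $O(\sqrt n\log^{3.5}m\cdot L\,\mathcal T_d)$.

More recently, Song and Zhang [SZ26] improved the self-concordance parameter of the Lee–Sidford barrier to $O(n\log^2m)$. For a polytope in $\mathbb R^n$ given by $m$ inequalities, this yields $O(\sqrt n\log m)$ Newton steps per bit of accuracy. That is not a bound on solves, because each step requires the Lewis weights of the current point, which are the solution of an inner convex program.

### The new result

**Theorem 1.** Let $N=\sqrt n\,\log(2m)\,\log(mU/\epsilon)$. There is a randomized algorithm whose output always lies in $\Omega$ and has cost at most $\mathrm{OPT}+\epsilon$. It uses
$$O(N)\text{ solves},\qquad O(N\,\mathcal T_w)\text{ work},\qquad O\big(N(\mathcal T_d+\log 2m)\big)\text{ depth}.$$
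These bounds hold in expectation and with probability at least $1-1/(2m)$. They include initialization and all weight computations.

This removes three of the four logarithms in the main theorem of [S26] and improves its depth bound. We do not prove Song's conjecture, since one factor $\log m$ remains.

### The idea

Call the leverage score of a row divided by its weight its *score*. A short step along a weighted central path is safe if all scores are $O(1)$. It makes rapid progress if the total weight is $O(n)$. The methods of [LS19, S26] obtain both properties by tracking Lewis weights accurately.

We instead let all weights decay at a common slow rate. At each step we add a *nonnegative* increment along the gradient of an exponential potential of the scores. The increment moves the iterate by a vector $J$ and adds a matrix $G\succeq0$ to the Hessian. The movement in turn removes a matrix $M\succeq0$, with $\|M\|_F$ at most about $2\|J\|$. For one-sided constraints, the first-order change of the potential is proportional to
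$$-2\|J\|^2-\|G\|_F^2+\langle G,M\rangle,$$
which is at most about $-\|J\|^2$. This bound has a constant-factor margin, so crude one-sample estimates of the effects of $G$ and $M$ suffice. The only logarithm comes from the exponent of the potential.

We use several known ideas:

- Weighted paths, the role of the score, and the trigonometric barrier come from [LS14, LS19].
- Adding rows of large leverage goes back to Vaidya [V96]. Weight increases appear in flow algorithms [M13, LiS20].
- Exponential tracking potentials appear in [LS14, CLS19].
- Random estimates of leverage scores are due to [SS11]. Their changes are estimated in [LSW15, S26].
- Exact checkpoints on very long paths are used in [S26].

The proof below relies on no result from these papers.

## 2. Preliminaries

Products and quotients of vectors are coordinatewise. We write $\|\cdot\|$ for the Euclidean norm and $\|y\|_w^2=\sum_iw_iy_i^2$. For matrices, $\langle\cdot,\cdot\rangle$ is the trace inner product.

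### Coordinates

Let $\alpha_i=\pi/(u_i-l_i)$, with $\alpha_i=0$ for a half-line. A pair $(z,w)\in\mathbb R^m\times\mathbb R^m_{>0}$ is *valid* if $z_i<0$ whenever $u_i=\infty$, and $z_i>0$ whenever $l_i=-\infty$. For a valid pair define
$$s_i=\sqrt{z_i^2+\alpha_i^2w_i^2},\qquad \zeta_i=z_i/s_i\in[-1,1],$$
$$x_i=\begin{cases}\dfrac{l_i+u_i}{2}+\dfrac1{\alpha_i}\arctan\dfrac{z_i}{\alpha_iw_i},&\alpha_i>0,\\[2mm] (\text{the finite endpoint})-w_i/z_i,&\alpha_i=0.\end{cases}$$
Then $l<x<u$, and $x$ is unchanged when $(z,w)$ is multiplied by a positive scalar.

**Lemma 2.**

(a) $dx_i=(w_i\,dz_i-z_i\,dw_i)/s_i^2$.

(b) The distance from $x_i$ to each finite endpoint is at least $w_i/s_i$.

(c) $z_i(y-x_i)\le w_i$ for every real $y\in[l_i,u_i]$.

*Proof.* Part (a) follows by differentiation. For a half-line, (b) and (c) are immediate.

For a bounded interval, choose $\varphi\in(0,\pi/2]$ with $\sin\varphi=\alpha_iw_i/s_i$ and $\cos\varphi=|\zeta_i|$. The nearest endpoint is at distance $\varphi/\alpha_i$, so (b) follows from $\varphi\ge\sin\varphi$. If $z_i\ne0$, that endpoint lies in the direction $\operatorname{sign}z_i$, and (c) follows from $\varphi\le\tan\varphi$. If $z_i=0$, (c) is trivial. ∎

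### Normalized rows

Let $a_i^\top$ be the rows of $A$. Define
$$H=\sum_i\frac{w_i}{s_i^2}a_ia_i^\top,\qquad v_i=\frac{H^{-1/2}a_i}{s_i},\qquad r_i=\|v_i\|^2,\qquad R=H^{-1/2}(A^\top x-b).$$
We call $r_i$ the *score* of row $i$ and $R$ the *residual*.

For $y\in\mathbb R^m$ put $Q(y)=\sum_iw_iy_iv_iv_i^\top$. Since $Q(\mathbf 1)=I$, we have $r_i\le1/w_i$ and
$$\sum_iw_i(v_i^\top h)^2=\|h\|^2,\qquad \Big\|\sum_iw_iy_iv_i\Big\|\le\|y\|_w.\tag{1}$$
Also
$$\langle Q(y),Q(y')\rangle=\sum_{i,j}w_iw_j\,y_iy_j'\,(v_i^\top v_j)^2.\tag{2}$$
For nonnegative $y,y'$, this expression is nondecreasing in every coordinate. Using $y_iy_j\le(y_i^2+y_j^2)/2$ and (1) gives
$$\|Q(y)\|_F^2\le\sum_iw_ir_iy_i^2.\tag{3}$$

The algorithm never forms $H^{-1/2}$. It only handles vectors $H^{-1/2}y$ with $y$ known. One solve gives $H^{-1}y$. From this we get the norm of $H^{-1/2}y$ and its inner products $a_i^\top H^{-1}y/s_i$ with all the $v_i$.

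**Lemma 3 (rounding).** Suppose $|v_i^\top R|\le1/2$ for all $i$, and put
$$\bar x_i=x_i-(w_i/s_i)\,v_i^\top R.$$
Then $\bar x\in\Omega$, and $w_i/s_i\le U$ for all $i$. If moreover $z+tc\in\operatorname{range}(A)$ for some $t>0$, then $c^\top\bar x\le\mathrm{OPT}+3\|w\|_1/(2t)$.

*Proof.* We have $H^{-1/2}(A^\top\bar x-b)=R-Q(\mathbf 1)R=0$. Also $|\bar x_i-x_i|\le w_i/(2s_i)$. By Lemma 2(b), $\bar x\in\Omega$, and $\bar x_i$ has distance at least $w_i/(2s_i)$ from each finite endpoint. By the definition of $U$, this distance is at most $U/4+U/4$. Hence $w_i/s_i\le U$.

For an optimal $x^*$, the vector $\bar x-x^*$ is orthogonal to $\operatorname{range}(A)$. Lemma 2(c) and $|z_i|\le s_i$ give
$$t\,c^\top(\bar x-x^*)=z^\top(x^*-x)+z^\top(x-\bar x)\le\tfrac32\|w\|_1.\qquad∎$$

## 3. One step of the algorithm

Let $\theta>0$ be a sufficiently small absolute constant. **In Sections 3 and 4, the constants in $O(\cdot)$ do not depend on $\theta$.** Set
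$$Z=\Big\lceil\frac m{\theta^6}\Big\rceil,\quad \lambda=\frac{\ln Z}\theta,\quad \tau=\frac{\theta^2}\lambda,\quad \eta=\theta^2\tau,\quad \rho=\frac{\theta\eta}{\sqrt n},\quad \gamma=\theta^2\rho,\quad W=\frac n{\theta^4}.$$
Here $\eta$ is the step length and $\gamma$ is the rate of progress. These parameters satisfy
$$\rho\sqrt n=\gamma\sqrt W=\theta\eta,\qquad \frac{\eta^2}\rho=\gamma W,\qquad \lambda\rho=\frac{\theta^5}{\sqrt n}\ge\frac4Z,\qquad \frac1\gamma=\frac{\sqrt n\,\ln Z}{\theta^8}.\tag{4}$$

A *state* is a triple $(z,w,\beta)$ in which $(z,w)$ is valid, $w_i\ge1/m$, $\|w\|_1\le Z$, and $\beta\in\mathbb R^m_{\ge0}$. The number $e^{\beta_i}$ serves as an approximate upper bound on $r_i$. For a state define
$$p_i=\frac{e^{\lambda\beta_i}}{w_i},\qquad k_i=1-\zeta_i^2+\frac1\lambda,\qquad E(\kappa)=\sum_i\kappa p_i\Big(\rho+\min\Big\{\frac{\kappa p_ik_i}{w_i},\tau\Big\}\Big).$$
Note that $2E(\kappa)\le E(2\kappa)\le4E(\kappa)$.

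The following procedure takes a state and a vector $f\in\mathbb R^m$, which drives the motion along the path.

**Procedure Step$(f)$.**

1. *Increase the weights.* Let $\kappa_0$ be the largest integer power of $2$ with $E(\kappa_0)\le\eta^2$. Let $C=\{i:\kappa_0p_ik_i/w_i>\tau\}$ be the set of *capped* rows, and let $S$ be its complement. Let $\kappa\in(0,\kappa_0]$ be the largest number such that
$$J=\kappa\sum_{i\in S}p_i\zeta_iv_i$$
satisfies $\|J\|\le\eta$. Put
$$q_i=\begin{cases}\kappa p_i,&i\in S,\\ \tau w_i/k_i,&i\in C,\end{cases}\qquad w_i'=w_i+q_i+\frac\gamma m.$$

2. *Take a Newton step.* Put
$$h=-R+\sum_i\Big(\zeta_i(w_i'-w_i)-\frac{w_if_i}{s_i}\Big)v_i,\qquad \delta_i=v_i^\top h,\qquad \xi_i=\delta_i+\frac{f_i}{s_i}.$$
**Abort** if $\|\xi\|_\infty>2\eta$. Otherwise put $z'=z+s\xi$.

3. *Update the estimates.* Let $s'$ be the vector $s$ of the pair $(z',w')$. Put
$$\sigma_i=\ln(s_i'/s_i),\qquad \mu_i=\rho+2\max\{\sigma_i,0\}.$$
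Draw independent uniform signs $\omega_j,\omega_j'$ for $j\le m$, and compute
$$\widehat X_i=\Big(v_i^\top\sum_j\omega_j\sqrt{w_j\mu_j}\,v_j\Big)^2,\qquad \widehat Y_i=\Big(v_i^\top\sum_j\omega_j'\sqrt{q_j}\,v_j\Big)^2.$$
With $T_i=\min\{1.1\widehat X_i,\tau\}$ and $T_i'=\min\{0.9\widehat Y_i,\tau\}$, put
$$\beta_i^+=\max\{0,\ \beta_i-\rho/2-2\sigma_i+T_i-T_i'\}.$$

4. *Rescale.* Return $(z^+,w^+,\beta^+)$, where $(z^+,w^+)=(z',w')/(1+\gamma)$.

A superscript $+$ always refers to the returned state. Given the input, only $\beta^+$ is random. Since $s\delta=AH^{-1/2}h$,
$$z^+\equiv\frac{z+f}{1+\gamma}\pmod{\operatorname{range}(A)}.\tag{5}$$

### Bounds that hold for every state

Put $g_i=q_i/w_i$ and $d_i=(1-\zeta_i^2)g_i$. By construction,
$$q_i\le\kappa_0p_i,\qquad d_i+\frac{g_i}\lambda=k_ig_i\le\min\Big\{\frac{\kappa_0p_ik_i}{w_i},\tau\Big\},$$
and $k_ig_i=\tau$ for $i\in C$. In particular,
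$$g_i\le\theta^2,\qquad d_i\le\tau.\tag{6}$$
It also follows that $\sum_iq_i(\rho+k_ig_i)\le E(\kappa_0)\le\eta^2$. Hence
$$\sum_iq_i\le\gamma W,\qquad \sum_{i\in C}q_i\le\theta^2\eta,\qquad \|d\|_w^2\le\sum_iq_id_i\le\eta^2.\tag{7}$$

The weight increase is never too weak:
$$\Gamma:=\|J\|^2+\sum_i\kappa p_i(\rho+k_ig_i)\ge\eta^2/4.\tag{8}$$
Indeed, if $\kappa<\kappa_0$, then $\|J\|=\eta$. If $\kappa=\kappa_0$, the sum equals $E(\kappa_0)\ge E(2\kappa_0)/4>\eta^2/4$.

Next put $g_i'=(w_i'-w_i)/w_i$ and $d_i'=(1-\zeta_i^2)g_i'$. Because $w_i\ge1/m$,
$$0\le d_i'-d_i\le g_i'-g_i=\frac\gamma{mw_i}\le\gamma,\qquad \|d'-d\|_w\le\gamma.\tag{9}$$

Suppose the step does not abort. For a half-line we have $|z_i'-z_i|\le2\eta|z_i|$, so the whole segment from $(z,w)$ to $(z',w')$ is valid. Let $s_i(t)$, $0\le t\le1$, be the value of $s_i$ along this segment. Then
$$\frac{s_i(t)^2}{s_i^2}=(\zeta_i+t\xi_i)^2+(1-\zeta_i^2)(1+tg_i')^2=1+2t\zeta_i\xi_i+t^2\xi_i^2+td_i'(2+tg_i').\tag{10}$$
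Taking logarithms at $t=1$ and using (6) and (9) gives
$$\sigma_i=\zeta_i\xi_i+d_i+O(\xi_i^2+\theta^2d_i+\gamma),\qquad |\sigma_i|=O(\tau).\tag{11}$$

**Lemma 4.** A step that does not abort returns a state, and
$$\|w^+\|_1-(W+1)\le\frac{\|w\|_1-(W+1)}{1+\gamma}.\tag{12}$$
Given $\kappa_0$, a step and the next value $\kappa_0^+$ can be computed with at most four solves, $O(\operatorname{nnz}(A)+m)$ further work, and $O(\log2m)$ further depth.

*Proof.* Inequality (12) follows from (7). It preserves $\|w\|_1\le Z$, because $W+1\le Z$. Also $w_i^+\ge(1/m+\gamma/m)/(1+\gamma)=1/m$. Validity was shown above.

One solve is needed for each of $\kappa$, $\delta$, $\widehat X$ and $\widehat Y$. The remaining operations are a constant number of vector operations and products with $A$ or $A^\top$.

By (6), (9) and (11), each of $w_i$, $s_i$ and $e^{\lambda\beta_i}$ changes by a factor $1+O(\theta^2)$. The same holds for $p_i$ and for $k_i=\alpha_i^2w_i^2/s_i^2+1/\lambda$, and therefore for every value of $E$. Since $E(2\kappa)\ge2E(\kappa)$, we get $\kappa_0^+\in\{\kappa_0/2,\kappa_0,2\kappa_0\}$. Three evaluations of $E^+$ find it. ∎

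## 4. The potential

Define
$$\Phi=\sum_ip_i,\qquad \psi_i=(r_ie^{-\beta_i})^\lambda,\qquad \Psi=\sum_i\psi_i,\qquad \Xi=\Phi+\Psi.$$
The term $\Phi$ controls the size of the estimates. The term $\Psi$ controls how far the true scores exceed them.

A state is *good* if $\Xi\le Z^5$ and $\|R\|\le\theta\eta$. A vector $f$ is *admissible* if $f=0$, or if $\|f/s\|_\infty\le3\gamma$ and $\|w\|_1\le3W$.

**Proposition 5.** From a good state with an admissible $f$, the step does not abort, and
$$\|R^+\|\le\theta\eta,\qquad \mathbb E\,\Xi^+\le(1-1/Z)\,\Xi+Z^2.$$

The rest of this section proves the proposition, and we assume its hypotheses throughout. They give $e^{\lambda\beta_i}=p_iw_i\le Z^6$ and $r_i^\lambda=\psi_ie^{\lambda\beta_i}\le Z^{11}$. Thus
$$r_i\le e^{11\theta}=1+O(\theta).\tag{13}$$
By (4), they also give $\|f/s\|_w=O(\theta\eta)$.

### 4.1 The Newton step

By definition,
$$h-J=-R+\sum_{i\in C}q_i\zeta_iv_i+\frac\gamma m\sum_i\zeta_iv_i-\sum_iw_i\frac{f_i}{s_i}v_i.$$
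Bound the middle two terms by the triangle inequality, (7) and (13). Bound the last term by (1). This yields
$$\|h-J\|=O(\theta\eta).\tag{14}$$
Hence $\|h\|$, $\|\delta\|_\infty$, $\|\xi\|_\infty$ and $\|\xi\|_w$ are all at most $(1+O(\theta))\eta\le2\eta$. In particular, the step does not abort. Since $|\xi_i-\delta_i|\le3\gamma$, equation (11) becomes
$$\sigma_i=\zeta_i\delta_i+d_i+O(\delta_i^2+\theta^2d_i+\gamma).\tag{15}$$

Along the segment from $(z,w)$ to $(z',w')$, the numerator in Lemma 2(a) has the constant value $w_is_i(\xi_i-\zeta_ig_i')\,dt$. Rescaling does not change $x$. Therefore
$$s_i(x_i^+-x_i)=w_i(\xi_i-\zeta_ig_i')(1+\nu_i),\qquad \nu_i=\int_0^1\frac{s_i^2}{s_i(t)^2}\,dt-1.$$
By (10), $|\nu_i|=O(|\xi_i|+d_i')$. So $\|\nu\|_w=O(\eta)$, by (7) and (9).

The definition of $h$ says that $\sum_iw_i(\xi_i-\zeta_ig_i')v_i=-R$. Thus
$$H^{-1/2}(A^\top x^+-b)=\sum_iw_i(\xi_i-\zeta_ig_i')\,\nu_i\,v_i.$$
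Since $|\xi_i-\zeta_ig_i'|=O(\theta^2)$, this vector has norm $O(\theta^2\eta)$ by (1). Finally,
$$H^{-1/2}H^+H^{-1/2}=(1+\gamma)\,Q\big((1+g')e^{-2\sigma}\big)\succeq\tfrac12I.\tag{16}$$
It follows that $\|R^+\|=O(\theta^2\eta)\le\theta\eta$.

### 4.2 The change of the scores

Define
$$G=Q(g),\qquad M=Q(\mu),\qquad X_i=v_i^\top Mv_i,\qquad Y_i=v_i^\top Gv_i,$$
and
$$P=\|J\|^2+\sum_{i\in S}q_id_i\le2\eta^2.$$

**Lemma 6.** $\|M\|_F\le2\sqrt P+O(\theta\eta)$. In particular, $\|M\|_F\le3\eta$ and $X_i\le4\eta$.

*Proof.* Let $y_i=|\zeta_i\delta_i|+d_i\mathbf 1_{i\in S}$. Cauchy–Schwarz with the unit vector $(|\zeta_i|,\sqrt{1-\zeta_i^2})$ gives
$$y_i^2\le\delta_i^2+(1-\zeta_i^2)g_i^2\,\mathbf 1_{i\in S}.$$
Hence $\|y\|_w^2\le\|h\|^2+\sum_{i\in S}q_id_i$. By (3), (13) and (14),
$$\|Q(y)\|_F\le\sqrt P+O(\theta\eta).$$

By (15),
$$0\le\mu_i\le2y_i+2d_i\mathbf 1_{i\in C}+O(\delta_i^2+\theta^2d_i+\rho).$$
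The terms other than $2y_i$ are negligible:

- $\|Q(d\mathbf 1_C)\|_F\le\sum_{i\in C}q_ir_i=O(\theta^2\eta)$, by (7).
- $\|Q(\delta^2+\theta^2d)\|_F=O(\eta^2+\theta^2\eta)$, by (1), (3) and (7).
- $\|Q(\rho\mathbf 1)\|_F=\rho\sqrt n=\theta\eta$.

The monotonicity in (2) and the triangle inequality finish the proof. ∎

**Lemma 7.** $r_i^+\le e^{\gamma-\rho-2\sigma_i}\big(r_i+(1+\theta)X_i-(1-\theta)Y_i\big)$.

*Proof.* For each $j$,
$$(1+g_j')e^{-2\sigma_j}\ge e^\rho(1+g_j)(1-\mu_j)\ge e^\rho\big(1+g_j-(1+\theta^2)\mu_j\big).$$
Put $M'=(1+\theta^2)M$ and $\Delta=G-M'$. By (6) and Lemma 6, both $G$ and $M'$ lie between $0$ and $\theta^2I$.

The matrix in (16) is at least $(1+\gamma)e^\rho(I+\Delta)$. Also $s_i^+=e^{\sigma_i}s_i/(1+\gamma)$. Hence
$$r_i^+\le(1+\gamma)e^{-\rho-2\sigma_i}\,v_i^\top(I+\Delta)^{-1}v_i.$$
Now $\Delta^2\preceq2G^2+2M'^2\preceq2\theta^2(G+M')$, and so
$$(I+\Delta)^{-1}\preceq I-\Delta+2\Delta^2\preceq I+(1+\theta)M-(1-\theta)G.\qquad∎$$

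### 4.3 The samples

Put $\bar Y_i=\min\{Y_i,\theta\tau\}$.

**Lemma 8.** The variables $T_i$ and $T_i'$ are independent, and
$$\mathbb Ee^{\lambda T_i}\le e^{1.12\lambda X_i},\qquad \mathbb Ee^{-\lambda T_i}\le e^{-1.08\lambda X_i},$$
$$\mathbb Ee^{\lambda T_i'}\le e^{0.92\lambda Y_i},\qquad \mathbb Ee^{-\lambda T_i'}\le e^{-0.88\lambda\bar Y_i}.$$

*Proof.* Independence is clear. Let $F\ge0$ be a random variable with mean $a$ and $\mathbb EF^2\le3a^2$, and let $T=\min\{F,\tau\}$. Since $0\le\lambda T\le\theta^2$,
$$\mathbb Ee^{\lambda T}\le1+(1+\theta)\lambda a,\qquad \mathbb Ee^{-\lambda T}\le1-(1-\theta)\lambda\,\mathbb ET.$$

If $a\le\theta\tau$, then $T\ge F-F^2/\tau$ gives $\mathbb ET\ge(1-3\theta)a$. If $a>\theta\tau$, apply this bound to the smaller variable $(\theta\tau/a)F$. In both cases,
$$\mathbb ET\ge(1-3\theta)\min\{a,\theta\tau\}.$$

A linear combination of independent uniform signs has fourth moment at most three times its squared variance. We may therefore take $F=1.1\widehat X_i$ or $F=0.9\widehat Y_i$. Their means are $1.1X_i$ and $0.9Y_i$. By Lemma 6, $1.1X_i\le4.4\theta^2\tau\le\theta\tau$. The four bounds follow. ∎

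### 4.4 The drift of $\Psi$

If $r_i<0.95$, then $r_i^+\le1$ by (11) and Lemmas 6 and 7. Since $\beta_i^+\ge0$, we get $\psi_i^+\le1$.

If $r_i\ge0.95$, then (13) and Lemma 7 give
$$\ln(r_i^+/r_i)\le\gamma-\rho-2\sigma_i+1.06X_i-0.95Y_i.$$
Also $\beta_i^+-\beta_i\ge-\rho/2-2\sigma_i+T_i-T_i'$. The terms $2\sigma_i$ cancel, and
$$\psi_i^+\le\psi_i\exp\Big(\lambda\big(\gamma-\rho/2+1.06X_i-0.95Y_i-T_i+T_i'\big)\Big).$$
By Lemma 8, $\mathbb E\psi_i^+\le e^{-\lambda\rho/3}\psi_i$.

Summing over both kinds of rows gives
$$\mathbb E\Psi^+\le(1-\lambda\rho/4)\Psi+m.\tag{17}$$

### 4.5 The drift of $\Phi$

**A bound for each row.** We use three inequalities:
$$e^{\lambda\max\{0,a\}}\le1+e^{\lambda a},\qquad \frac1{w_i^+}\le m,\qquad \frac{w_i}{w_i^+}\le\frac{1+\gamma}{1+g_i}\le e^{\gamma-0.9g_i}.$$
Together with Lemma 8, they give
$$\mathbb Ep_i^+\le m+p_i\exp\Big(\gamma-0.9g_i+\lambda\big(-\rho/2-2\sigma_i+1.12X_i-0.88\bar Y_i\big)\Big).$$
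Substitute (15), and use $\lambda\ge1/\theta$ and $\gamma=\theta^2\rho$. The exponent is at most $\lambda(-2\zeta_i\delta_i+\Lambda_i-V_i)$, where
$$\Lambda_i=1.12X_i+\lambda\delta_i^2,\qquad V_i=0.4\rho+1.95d_i+0.9g_i/\lambda+0.88\bar Y_i.$$

Both $\Lambda_i$ and $V_i$ are nonnegative. The numbers $\lambda|\delta_i|$, $\lambda\Lambda_i$ and $\lambda V_i$ are all $O(\theta^2)$. Thus
$$\lambda(-2\zeta_i\delta_i+\Lambda_i-V_i)^2\le12\lambda\delta_i^2+O(\theta^2)(\Lambda_i+V_i).$$
Using $e^a\le1+a+a^2$ for $|a|\le1$, we obtain
$$\mathbb Ep_i^+\le m+p_i(1+\lambda B_i),\tag{18}$$
where, with $K=1.15M+14\lambda hh^\top$,
$$B_i=-2\zeta_i\delta_i+\big(v_i^\top Kv_i-0.85\bar Y_i\big)-1.9d_i-\frac{g_i}{2\lambda}-\frac\rho3.$$
By Lemma 6 and $\lambda\eta=\theta^4$,
$$\|K\|_F\le2.3\sqrt P+O(\theta\eta),\qquad v_i^\top Kv_i=O(\eta)=O(\theta^2\tau).\tag{19}$$

**Capped rows.** For $i\in C$ we have $d_i+g_i/\lambda=k_ig_i=\tau$. Therefore
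$$B_i\le O(\theta^2\tau)-\frac\tau2-\frac\rho3\le-\frac13(\rho+k_ig_i).\tag{20}$$

**Uncapped rows.** For $i\in S$ we have $q_i=\kappa p_i$. By (14),
$$\sum_{i\in S}q_i\zeta_i\delta_i=J^\top h=\|J\|^2+O(\theta\eta^2).\tag{21}$$

Next consider the bracket in $B_i$. By (19), it is negative when $Y_i>\theta\tau$. Let $G_0=\sum q_iv_iv_i^\top$, summed over those $i\in S$ with $Y_i\le\theta\tau$. All increments $q_i$ are nonnegative, so (2) gives $\langle G_0,G\rangle\ge\|G_0\|_F^2$. Hence
$$\begin{aligned}\sum_{i\in S}q_i\big(v_i^\top Kv_i-0.85\bar Y_i\big)&\le\langle G_0,K\rangle-0.85\langle G_0,G\rangle\\&\le\|G_0\|_F\|K\|_F-0.85\|G_0\|_F^2\\&\le\|K\|_F^2/3.4\\&\le1.56P+O(\theta\eta^2).\end{aligned}\tag{22}$$

Recall that $P=\|J\|^2+\sum_{i\in S}q_id_i$. Both $2-1.56$ and $1.9-1.56$ exceed $1/3$. So (21) and (22) give
$$\sum_{i\in S}\kappa p_iB_i\le-\frac13\Big(\|J\|^2+\sum_{i\in S}\kappa p_i(\rho+k_ig_i)\Big)+O(\theta\eta^2).$$

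**All rows.** Add (20), multiplied by $\kappa p_i$, for each $i\in C$. Since $\Gamma\ge\eta^2/4$ by (8),
$$\kappa\sum_ip_iB_i\le-\frac\Gamma3+O(\theta\eta^2)\le-\frac\Gamma4\le-\frac{\kappa\rho\,\Phi}4.$$
Divide by $\kappa$ and sum (18) over $i$:
$$\mathbb E\Phi^+\le(1-\lambda\rho/4)\Phi+m^2.\tag{23}$$

We have $\lambda\rho/4\ge1/Z$ and $m^2+m\le Z^2$. Adding (17) and (23) completes the proof of Proposition 5. ∎

## 5. Proof of Theorem 1

Fix $\theta$ small enough for Sections 3 and 4. Then $Z=O(m)$ and $1/\gamma=O(\sqrt n\log2m)$.

### Initialization

Start with $w=\mathbf 1$ and $\beta=0$. Let $z^0$ be the vector for which $(z^0,\mathbf 1)$ is valid and defines the point $x^0$. It is obtained by inverting the formula for $x_i$.

Then $R=0$ and $r_i\le1$, so $\Xi\le2m$. If $z_i^0\ne0$, apply Lemma 2(c) at the endpoint in the direction $\operatorname{sign}z_i^0$, which is finite by validity. This gives $\|z^0\|_\infty\le U/4$.

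In this state $\kappa m\rho\le E(\kappa)\le\kappa m(\rho+\tau)$. Thus $O(\log2m)$ evaluations of $E$ find the first $\kappa_0$.

### The schedule

Let $N_1$ be the least integer for which $t_1:=(1+\gamma)^{-N_1}\le\gamma/(mU^2)$. Let $N_2$ be the least integer for which $t_2:=t_1(1+\gamma)^{N_2-1}\ge2Z/\epsilon$. The algorithm has three stages.

1. Perform $N_1$ steps with $f=0$.
2. Perform one step with $f=-t_1(z^0+c)$.
3. Perform $N_2$ steps with $f=(2\gamma+\gamma^2)z$, where $z$ is the current vector.

The total number of steps is
$$N_1+1+N_2=O\Big(\frac1\gamma\log\frac{mUZ}{\gamma\epsilon}\Big)=O(N).$$

By (5), modulo $\operatorname{range}(A)$ we have $z\equiv t_1z^0$ after stage 1 and $z\equiv-t_1c/(1+\gamma)$ after stage 2. Each step of stage 3 multiplies this class by $1+\gamma$. So at the end
$$z+t_2c\in\operatorname{range}(A).\tag{24}$$

The prescribed $f$ is admissible whenever the current state is good. This is trivial in stage 1. After stage 1, inequality (12) gives $\|w\|_1\le W+1+mt_1\le3W$ at all times. In stage 3, $|f_i|\le3\gamma|z_i|\le3\gamma s_i$.

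For stage 2, note that a good state satisfies the hypothesis of Lemma 3, by (13). That lemma gives $1/s_i\le U/w_i\le mU$. Hence
$$|f_i|/s_i\le t_1\cdot(U/2)\cdot mU\le\gamma.$$

### Checkpoints

The number of steps may be much larger than any fixed power of $m$. We therefore split the schedule into consecutive *epochs* of $Z^2$ steps, of which the last may be shorter.

Call a state a *checkpoint* if $\Xi\le Z^4$ and $\|R\|\le\theta\eta$. The initial state is a checkpoint. The condition can be tested exactly with $m+1\le Z^2$ solves.

An *attempt* runs one epoch from its saved starting state and saved $\kappa_0$, using fresh signs. It is accepted if no step aborts and the following test passes.

- For an epoch other than the last, the final state must be a checkpoint.
- For the last epoch, the final state must satisfy $\max_i|v_i^\top R|\le1/2$. This test takes one solve.

A rejected attempt is repeated. When the last epoch is accepted, the algorithm outputs the point $\bar x$ of Lemma 3.

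### Correctness

By the last test, (24) and Lemma 3, the output lies in $\Omega$ and satisfies
$$c^\top\bar x\le\mathrm{OPT}+\frac{3Z}{2t_2}\le\mathrm{OPT}+\epsilon.$$
This holds for every outcome of the random signs.

### Cost

Consider an attempt that starts at a checkpoint. Let $\Xi_j$ be the potential after $j$ steps. Let $j^*$ be the first index with $\Xi_j>Z^5$, or $\infty$ if there is none. By induction and Proposition 5, all states before time $j^*$ are good, and no step from such a state aborts.

Before time $j^*$, the expected increase of $\Xi$ is at most $Z^2$ per step. Stop the process at $j^*$ or at the end of the epoch. The stopped potential has expectation at most $Z^4+Z^2\cdot Z^2$. By Markov's inequality,
$$\Pr[j^*<\infty]\le2/Z.$$
If $j^*=\infty$, the final state is good, which suffices for acceptance in the last epoch.

For any other epoch, put $b_j=\mathbb E[\Xi_j\mathbf 1_{j<j^*}]$. Proposition 5 gives $b_{j+1}\le(1-1/Z)b_j+Z^2$. Hence
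$$b_{Z^2}\le e^{-Z}Z^4+Z^3\le2Z^3.$$
The probability that $j^*=\infty$ and the final potential exceeds $Z^4$ is therefore at most $2/Z$.

Thus every attempt is rejected with conditional probability at most $4/Z$. The expected number of rejected attempts in an epoch is at most $8/Z$.

By Lemma 4, every attempt at an epoch of $j$ steps, including its test, costs $O(j)$ solves, $O(j\mathcal T_w)$ work and $O(j(\mathcal T_d+\log2m))$ depth. This holds whether or not the attempt is accepted.

The accepted attempts have total length $N_*=N_1+1+N_2=O(N)$. Charge each rejected attempt the full length of its epoch. The total charge has expectation at most $8N_*/Z$. By Markov's inequality, it exceeds $N_*$ with probability at most $8/Z\le1/(2m)$. This proves Theorem 1. ∎
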